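\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The number of copies of an arbitrary graph]{On the number of copies of an arbitrary graph in a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be any graph on at most $n$ vertices, let $X$ be the number of its copies in $G(n,p)$, and put $M(p)=\E X^2/(\E X)^2$. We prove that a.a.s.\ either $X=0$, or $X$ lies between $\E X/M(p/64)$ and $\E X/M(64p)$, up to a factor that grows arbitrarily slowly. Up to a polynomial factor, the same holds throughout the random graph process, and in particular at the moment when the first copy of $H$ appears. Nothing needs to be known about the threshold of $H$. This extends the counting theorems of Glebov and Krivelevich from Hamilton cycles to all graphs, digraphs and hypergraphs, and gives the order of the error term for spanning trees of bounded degree, hypergraph perfect matchings and graph factors. We also prove a counting version of the fractional Kahn--Kalai theorem.
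\end{abstract}

\maketitle

\section{Introduction}

Once a random graph contains a copy of a given graph $H$, how many copies does it contain? In this paper we study this question for all graphs $H$. The graph may depend on the number $n$ of vertices in any way, and may be spanning.

Let $X$ be the number of copies of $H$ in $G(n,p)$. For fixed $H$ it is classical that $X/\E X\to1$ in probability as soon as $p$ is well above the threshold (see~\cite{JLR}). Large graphs behave differently, and the Hamilton cycle is the best studied example. Janson~\cite{Janson} proved that its count is asymptotically log-normal for $n^{-1/2}\ll p\ll 1$, and is typically smaller than its mean by a factor $e^{(1+o(1))/p}$; see also Gao~\cite{Gao}. Improving on Cooper and Frieze~\cite{CF}, Glebov and Krivelevich~\cite{GK} showed that $X=(1+o(1))^n\,\E X$ whenever $G(n,p)$ is a.a.s.\ Hamiltonian, and they proved the corresponding hitting time statement. Thus a single edge takes the number of Hamilton cycles from zero to nearly its expected value. Frieze~\cite[Section 2.2]{Frieze} asks for the size of the error term.

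Results of this type have been proved for one structure at a time, by arguments adapted to that structure. For the existence problem there is by now a general theory, which locates every threshold up to a logarithmic factor~\cite{FKNP,PP}. Our main result is a general theorem for the counting problem. It involves only the normalized second moment
\[
M(p)=\frac{\E X^2}{(\E X)^2}=\E\,p^{-e(H_1\cap H_2)},
\]
where $H_1,H_2$ are independent uniformly random copies of $H$ in $K_n$. This function is non-increasing and $M(1)=1$. We put $M(p)=1$ for $p>1$.

\begin{theorem}\label{main}
For every $n$, every graph $H$ on at most $n$ vertices and every $0<p\le1$,
\[
\E\left[\frac{\E X}{X};\,X>0\right]\le M(p/64)
\qquad\text{and}\qquad
\E\sqrt{\frac{X}{\E X}}\le \frac1{\sqrt{M(64p)}}.
\]
Consequently, for every $\omega>1$, with probability at least $1-2/\sqrt\omega$ either $X=0$ or
\begin{equation}\label{law}
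\frac{\E X}{\omega\, M(p/64)}\le X\le\frac{\omega\,\E X}{M(64p)}.
\end{equation}
\end{theorem}

For spanning graphs near their threshold, $M(p)$ is often nearly exponential in $n$, and the second moment method then gives only a tiny lower bound on $\Pr(X>0)$. Theorem~\ref{main} says that the second moment nevertheless governs the typical value of $X$. It applies below, inside and above the threshold window, and so it has a hitting time version. Let $N=\binom n2$, let $(G_m)_{m\le N}$ be the random graph process, and let $\tau$ be the first $m$ for which $G_m$ contains a copy of $H$. We write $\E_pX$ for the mean of $X$ in $G(n,p)$.

\begin{theorem}\label{hitting}
For every sequence of graphs $H$ on at most $n$ vertices, a.a.s.\ the following holds for all $m\ge\tau$, with $p=m/N$:
\[
N^{-5}\,\frac{\E_p X}{M(p/64)}\le X(G_m)\le N^{5}\,\frac{\E_p X}{M(64p)}.
\]
\end{theorem}

To make these bounds explicit, let $c(F,G)$ be the number of copies of $F$ in $G$, put $\ell=e(H)$, and define
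\[
q(H)=\max_{F}\left(\frac{c(F,H)}{c(F,K_n)}\right)^{1/e(F)},
\qquad
\Psi(p)=\sum_{F\text{ connected}}\frac{c(F,H)^2}{c(F,K_n)\,p^{e(F)}}.
\]
Here $F$ runs over the isomorphism types of non-empty subgraphs of $H$. The parameter $q(H)$ is the least density at which every $F$ is expected to occur as often as it does in $H$ (compare~\cite{MNSZ1}). It satisfies $q(H)\le 2p_c$, where $p_c$ is the density at which $\Pr(X>0)=1/2$.

\begin{corollary}\label{first}
If $\ell\to\infty$ and $p\gg q(H)$, then a.a.s.\ either $X=0$ or $X=(1+o(1))^\ell\,\E X$. Moreover, for every fixed $\eps>0$,
\[
\Pr\left(0<X\le e^{-\eps\ell}\,\E X\right)\le e^{-\omega(\ell)}.
\]
In particular, $X=(1+o(1))^\ell\,\E X$ a.a.s.\ whenever $\ell\to\infty$ and $p\gg p_c$.
\end{corollary}

For the Hamilton cycle $q(H)=O(1/n)$. Given the classical results on the appearance of Hamilton cycles, both theorems of~\cite{GK} are therefore special cases of the results above. When the degrees of $H$ are bounded, the error term can be read off from its connected subgraphs.

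\begin{theorem}\label{bounded}
For every $\Delta$ there is a $C$ such that, if $H$ has maximum degree at most $\Delta$ and $q(H)/64\le p\le1/128$, then
\[
\Psi(Cp)\le\ln M(64p)\le\ln M(p/64)\le\Psi(p/C).
\]
Hence, for any $\omega\to\infty$, a.a.s.\ either $X=0$ or
\[
\Psi(Cp)-\omega\le\ln(\E X/X)\le\Psi(p/C)+\omega.
\]
\end{theorem}

All of these statements also hold for random digraphs and random $r$-uniform hypergraphs, with $N$ the number of possible edges. Only the constant $C$ depends on $r$. Here are some examples.

\begin{corollary}\label{examples}
Let $H$ and $\lambda$ be as in one of the following cases.
\begin{itemize}
\item[(a)] $H$ is a spanning tree of bounded degree, a Hamilton cycle (undirected, or with any prescribed orientation), or an $r$-uniform perfect matching or loose Hamilton cycle with $r$ fixed; and $\lambda=n^2/(Np)$.
\item[(b)] $H$ is an $F$-factor for a fixed connected graph $F$; and $\lambda=\max n^{2-v(F')}p^{-e(F')}$, taken over the non-empty connected $F'\subseteq F$.
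\item[(c)] $H$ is the square of a Hamilton cycle, $p\ge Kn^{-1/2}$ for a large constant $K$; and $\lambda=1/p$.
\end{itemize}
If $\lambda\to\infty$ and $X>0$ a.a.s., then $X=e^{-\Theta(\lambda)}\,\E X$ a.a.s. Furthermore, in case~(a) and for $K_s$-factors with $s$ fixed, a.a.s.
\[
X(G_\tau)=e^{-\Theta(n/\ln n)}\,\E_{\tau/N}X .
\]
\end{corollary}

Theorem~\ref{main} also shows that the second moment finds, up to a constant factor in $p$, the point where any subgraph count becomes concentrated.

\begin{corollary}\label{conc}
For every sequence $H$ and every $p=p(n)$, with convergence of $X/\E X$ in probability,
\begin{align*}
M(p)\to1\ &\Longrightarrow\ X/\E X\to1\ \Longrightarrow\ M(64p)\to1,\\
M(64p)\to\infty\ &\Longrightarrow\ X/\E X\to0\ \Longrightarrow\ M(p)\to\infty .
\end{align*}
\end{corollary}

The only property of subgraphs used in Theorem~\ref{main} is that any two copies of $H$ are equivalent under a symmetry. Our last result needs no symmetry. A family $\cH$ of $\ell$-subsets of a finite set is \emph{$q$-spread} if every set $A$ lies in at most $q^{|A|}|\cH|$ of its members. Frankston, Kahn, Narayanan and Park~\cite{FKNP} proved that a random subset of density $Kq\ln\ell$ is likely to contain a member of such a family. We show that it contains nearly as many as expected.

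\begin{theorem}\label{spread}
There is an absolute constant $K$ with the following property. Let $\cH$ be a $q$-spread family of $\ell$-sets, let $Kq\ln\ell\le p\le1$, and let $X$ count the members of $\cH$ in a binomial random subset of density $p$. Then, with probability tending to one as $\ell,\omega\to\infty$,
\[
X\ge \omega^{-1}e^{-512\,\ell q/p}\,\E X .
\]
In particular, $X=(1+o(1))^\ell\,\E X$ with probability tending to one.
\end{theorem}

Let us compare these results with what was known for other structures. Directed Hamilton cycles were counted up to a factor $e^{o(n)}$ by Ferber, Kronenberg and Long~\cite{FKL}, and at the hitting time by Ferber, Kwan and Sudakov~\cite{FKS}. Ferber and Long~\cite{FL} treated arbitrary orientations somewhat above the threshold. Johansson, Kahn and Vu~\cite{JKV} counted strictly balanced factors up to a factor $e^{O(n)}$, and Kahn~\cite{Kahn} counted hypergraph perfect matchings at the hitting time up to a factor $e^{o(n)}$. In these last two papers the count is the means of proving existence, which our argument does not do. Morris and Riordan~\cite{MR} gave an upper bound on the typical number of clique factors. Finally, $X/\E X\to0$ holds exactly when a random copy of $H$ planted in $G(n,p)$ can be detected with vanishing error probability. Corollary~\ref{conc} thus locates the threshold density for this problem, studied for general $H$ in~\cite{EH}, up to a factor $64$.

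\subsection{Definitions and notation}

We abbreviate ``with probability tending to one'' by a.a.s., and write $\E[Y;\mathcal A]$ for the integral of $Y$ over the event $\mathcal A$. Graphs are identified with their edge sets, so isolated vertices are ignored, and $H$ always has an edge.

We work with a finite set $\Omega$ and a non-empty family $\cH$ of $\ell$-subsets of $\Omega$. The family is \emph{symmetric} if the permutations of $\Omega$ that preserve $\cH$ act transitively on $\cH$. The copies of a graph, digraph or hypergraph in the complete one form a symmetric family.

Let $\mu$ be the uniform probability measure on $\cH$. For $A\subseteq\Omega$ put $\mu[A]=\mu(\{S:A\subseteq S\})$. For the copies of $H$ we have $\mu[A]=c(A,H)/c(A,K_n)$, so this family is $q(H)$-spread.

The random set $W_p$ contains each element of $\Omega$ independently with probability $p$. For $\cG\subseteq\cH$ and $W\subseteq\Omega$ let
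\[
Z^{\cG}_p(W)=p^{-\ell}\mu(\{S\in\cG:S\subseteq W\}),\qquad Z_p=Z_p^{\cH}.
\]
If the argument is omitted, it is $W_p$. Thus $Z_p=X/\E X$. Conditioned on containing $S_0$, the set $W_p$ is distributed as $W_p\cup S_0$. Hence, for every function $f$,
\begin{equation}\label{plant}
\E\left[Z_p^{\cG}f(W_p);\,Z_p^{\cG}>0\right]=\sum_{S_0\in\cG}\mu(S_0)\,\E f(W_p\cup S_0).
\end{equation}

For $S_0\in\cH$ and $0<p\le 1$ put
\begin{equation}\label{MS}
M_{S_0}(p)=\sum_{S\in\cH}\mu(S)p^{-|S\cap S_0|}=\sum_{A\subseteq S_0}\mu[A]\left(\frac{1-p}p\right)^{|A|}.
\end{equation}
Averaging over $S_0$ gives
\begin{equation}\label{M}
M(p)=\E Z_p^2=\sum_{S_0\in\cH}\mu(S_0)M_{S_0}(p)=\sum_{A\subseteq\Omega}\mu[A]^2\left(\frac{1-p}p\right)^{|A|}.
\end{equation}
If $\cH$ is symmetric, then $M_{S_0}=M$ for all $S_0$. If $\cH$ is $q$-spread, then \eqref{MS} and \eqref{M} give
\begin{equation}\label{Mq}
M(p)\le(1+q/p)^\ell\le e^{\ell q/p}.
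\end{equation}

\subsection{Outline of the proofs}

Section~\ref{proofs} proceeds as follows.
\begin{itemize}
\item By \eqref{plant}, the normalized count in a random set with a planted member has inverse moment at most one. In Lemma~\ref{split} we write the random set as a union of $k$ independent parts, each of which gives an unbiased estimate of the whole count. This turns a bound on one negative moment into a bound on a higher one.
\item In Lemma~\ref{negative} we use symmetry to remove the planted member. This costs one power of the count and proves the first inequality of Theorem~\ref{main}.
\item In Lemma~\ref{prune} we show that every family has a large subfamily to which the same argument applies.
\item Lemma~\ref{smooth} bounds the inverse moment of a smoothed count.
\item In Lemma~\ref{upper} we deduce that planting a member increases the smoothed count by a factor of about $M(64p)$ or more. This gives the second inequality of Theorem~\ref{main}.
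\item Lemma~\ref{psi} compares $\ln M$ with $\Psi$. The theorems and corollaries are then derived in turn.
\end{itemize}

Identity \eqref{plant} is standard. It underlies the harmonic mean formula of Aldous~\cite{Aldous} and the planting trick of Achlioptas and Coja-Oghlan~\cite{AC}, which Mossel, Niles-Weed, Sun and Zadik~\cite{MNSZ2} combined with a second moment estimate to prove the spread lemma. Lower bounds on a smooth partition function in terms of the overlap of two samples, as in Lemma~\ref{smooth}, are familiar from spin glasses, where they are obtained by concentration of measure~\cite{Talagrand}.

\section{The proofs}\label{proofs}

We begin with the main step of the lower bound. It holds for every family.

\begin{lemma}\label{split}
Let $S_0\in\cG\subseteq\cH$, let $k$ be a positive integer, let $0<s\le1$, and put $p_1=1-(1-p)^{1/k}$. Then
\[
\E\left[ Z^{\cG}_p(W_p\cup S_0)^{-ks/2}\right]\le
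\left(\E\left[ Z^{\cG}_{p_1}(W_{p_1}\cup S_0)^{-s}\right]\right)^{3k/4}M_{S_0}(p/k^3)^{ks/4}.
\]
\end{lemma}

\begin{proof}
Put $\theta=p_1/p$, so that $1/k\le\theta\le1$. For $U\subseteq\Omega$ and real $u$ define
\[
Y_u(U)=p_1^{-\ell}\sum_{S\in\cG,\ S\subseteq U\cup S_0}\mu(S)\,\theta^{u|S\cap S_0|}.
\]
This is positive because of the term $S=S_0$.

Let $U_1,\dots,U_k$ be independent copies of $W_{p_1}$. Their union $W$ is distributed as $W_p$. For each fixed $i$, given $W$, the elements of $W$ belong to $U_i$ independently with probability $\theta$. Therefore
\[
\E[Y_1(U_i)\mid W]
=p_1^{-\ell}\sum_{S\in\cG,\ S\subseteq W\cup S_0}\mu(S)\,\theta^{|S\cap S_0|}\theta^{|S\setminus S_0|}
=Z_p^{\cG}(W\cup S_0).
\]
Averaging over $i$ and using the inequality of arithmetic and geometric means, we get
\[
Z_p^{\cG}(W\cup S_0)\ge\E\Big[\prod_{i=1}^kY_1(U_i)^{1/k}\,\Big|\,W\Big].
\]
The function $x^{-ks/2}$ is decreasing and convex. By Jensen's inequality and the independence of the $U_i$,
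\begin{equation}\label{tensor}
\E\left[ Z_p^{\cG}(W\cup S_0)^{-ks/2}\right]\le\E\prod_{i=1}^kY_1(U_i)^{-s/2}=\left(\E\left[ Y_1(U_1)^{-s/2}\right]\right)^k .
\end{equation}

From now on the argument of $Y_u$ is $U_1$. H\"older's inequality for the sum over $S$ gives $Y_0\le Y_1^{2/3}Y_{-2}^{1/3}$, that is,
\[
Y_1^{-s/2}\le (Y_0^{-s})^{3/4}(Y_{-2}^{s})^{1/4}.
\]
Applying H\"older's inequality to the expectation, and using $s\le1$, we obtain
\[
\E\big[Y_1^{-s/2}\big]\le\left(\E\big[Y_0^{-s}\big]\right)^{3/4}\left(\E Y_{-2}\right)^{s/4}.
\]
Here $Y_0=Z^{\cG}_{p_1}(U_1\cup S_0)$. Also $p_1\theta^2=p\theta^3\ge p/k^3$, so
\[
\E Y_{-2}=\sum_{S\in\cG}\mu(S)(p_1\theta^2)^{-|S\cap S_0|}\le M_{S_0}(p/k^3).
\]
Substituting into \eqref{tensor} finishes the proof.
\end{proof}

For a symmetric family, we need no further work to bound the first factor on the right.

\begin{lemma}\label{negative}
If $\cH$ is symmetric, then for every positive integer $k$,
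\[
\E\left[Z_p^{1-k/2};\,Z_p>0\right]\le M(p/k^3)^{k/4}.
\]
\end{lemma}

\begin{proof}
Let $p_1$ be as in Lemma~\ref{split}. By \eqref{plant} with $f=1/Z_{p_1}$,
\[
\sum_{S_0\in\cH}\mu(S_0)\,\E\left[ Z_{p_1}(W_{p_1}\cup S_0)^{-1}\right]=\Pr(Z_{p_1}>0)\le1 .
\]
By symmetry the expectations on the left are all equal, so each is at most one. Lemma~\ref{split} with $s=1$ and $\cG=\cH$ now gives
\[
\E\left[ Z_p(W_p\cup S_0)^{-k/2}\right]\le M(p/k^3)^{k/4}
\]
for every $S_0$. The claim follows from \eqref{plant} with $f=Z_p^{-k/2}$.
\end{proof}

Without symmetry, a bound on average over $S_0$ does not give a bound for every $S_0$. We get around this by discarding part of the family.

\begin{lemma}\label{prune}
For every $\cH$ and $p$ there is a subfamily $\cG\subseteq\cH$ with $\mu(\cG)\ge1/4$ and
\[
\E\left[1/Z_p^{\cG};\,Z_p^{\cG}>0\right]\le2^{14}M(p/512).
\]
\end{lemma}

\begin{proof}
Let $\cH_0$ consist of the $S_0\in\cH$ with $M_{S_0}(p/512)\le4M(p/512)$. Then $\mu(\cH_0)\ge3/4$ by Markov's inequality. Put $p_1=1-(1-p)^{1/8}$, and choose $\cG\subseteq\cH_0$ to minimize
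\[
\Phi(\cG)=\E\sqrt{Z^{\cG}_{p_1}}-2\mu(\cG).
\]
We have $-2\mu(\cG)\le\Phi(\cG)\le\Phi(\cH_0)\le1-3/2$, and so $\mu(\cG)\ge1/4$.

Let $S_0\in\cG$. We use the minimality of $\Phi(\cG)$, and then the inequality $\sqrt x-\sqrt y\ge(x-y)/(2\sqrt x)$ on the event $S_0\subseteq W_{p_1}$. This gives
\[
2\mu(S_0)\ge\E\sqrt{Z^{\cG}_{p_1}}-\E\sqrt{Z^{\cG\setminus\{S_0\}}_{p_1}}
\ge\frac{\mu(S_0)}2\,\E\left[ Z^{\cG}_{p_1}(W_{p_1}\cup S_0)^{-1/2}\right].
\]
The last expectation is therefore at most $4$. By Lemma~\ref{split} with $k=8$ and $s=1/2$,
\[
\E\left[ Z^{\cG}_p(W_p\cup S_0)^{-2}\right]\le4^6M_{S_0}(p/512)\le2^{14}M(p/512).
\]
Now apply \eqref{plant} with $f=(Z_p^{\cG})^{-2}$.
\end{proof}

We turn to the upper bound. It uses a count in which missing elements are allowed but penalized. For $R,W\subseteq\Omega$ and a probability measure $\nu$ on the subsets of $\Omega$, put
\[
w_R(W)=\left(\frac56\right)^{|R|}\left(1+\frac1{5p}\right)^{|R\cap W|},
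\qquad
T_\nu(W)=\sum_R\nu(R)\,w_R(W).
\]
Suppose that each element of $R$ is added to $W_p$ independently with probability $1/6$. Such an element is then absent with probability $\frac56(1-p)$ and present with probability $\frac56(1+\frac1{5p})p$. So $w_R$ is the density of the resulting random set with respect to $W_p$. If $R$ is first drawn from $\nu$, the density is $T_\nu$. In particular $\E T_\nu(W_p)=1$.

As for $\mu$, we write $\nu[B]$ for the probability that a set drawn from $\nu$ contains $B$. We also define
\[
J(\nu)=\sum_{R,R'}\nu(R)\nu(R')\left(1+\frac1{30p}\right)^{|R\cap R'|}=\sum_{B\subseteq\Omega}\nu[B]^2(30p)^{-|B|}.
\]

\begin{lemma}\label{smooth}
Every probability measure $\nu$ on the subsets of $\Omega$ satisfies
\[
\E[1/T_\nu(W_p)]\le8J(\nu).
\]
\end{lemma}

\begin{proof}
Put $u_\nu(R)=\sum_{R'}\nu(R')(1+\frac1{30p})^{|R\cap R'|}$, and let $u^*_\nu$ be its maximum over the support of $\nu$. We first show that
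\begin{equation}\label{sup}
\E[1/T_\nu(W_p)]\le u^*_\nu .
\end{equation}
Independently of $W_p$, draw $R'$ from $\nu$, and let $V$ contain each element of $R'$ independently with probability $1/6$. The set $W_p\cup V$ has density $T_\nu$, so $\E[1/T_\nu(W_p\cup V)]=1$. For fixed $W$ we have $w_R(W\cup V)\le w_R(W)(1+\frac1{5p})^{|R\cap V|}$, and hence
\[
\E_V T_\nu(W\cup V)\le\sum_R\nu(R)w_R(W)u_\nu(R)\le u_\nu^*\,T_\nu(W).
\]
By Jensen's inequality, $\E_V[1/T_\nu(W\cup V)]\ge1/(u_\nu^*T_\nu(W))$. Averaging over $W=W_p$ gives \eqref{sup}.

The $\nu$-average of $u_\nu$ is $J(\nu)$, so the sets $R$ with $u_\nu(R)\le2J(\nu)$ have total measure at least $1/2$. Let $\nu'$ be $\nu$ conditioned on these sets. Then $\nu'\le2\nu$, whence $T_{\nu'}\le2T_\nu$ and $u^*_{\nu'}\le4J(\nu)$. The lemma follows from \eqref{sup} applied to $\nu'$.
\end{proof}

Next we apply this to the members of $\cH$ that share $j$ elements with a planted member. We choose $j$ to give the largest term of a second moment sum. This choice ensures that the shared elements do not force much further overlap.

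\begin{lemma}\label{upper}
If $\cH$ is symmetric, then $\big(\E\sqrt{Z_p}\big)^2\le1/M(64p)$.
\end{lemma}

\begin{proof}
Since $\E\sqrt{Z_p}\le1$, we may assume that $p\le1/64$. Put
\[
a=\frac1{15p},\qquad \sigma_i=\sum_{|A|=i}\mu[A]^2,
\]
and choose $j\ge0$ to maximize $\sigma_ja^j$. As $\sigma_0=1$, we have $\sigma_j>0$. By \eqref{M},
\begin{equation}\label{maxterm}
M(64p)\le\sum_{i\ge0}\sigma_i(a/2)^i\le2\sigma_ja^j .
\end{equation}

For $S_0\in\cH$, the sum of $\mu[A]$ over the $j$-subsets $A$ of $S_0$ has $\mu$-average $\sigma_j$. By symmetry it equals $\sigma_j$ for every $S_0$. We can therefore make the following experiment. Choose a $j$-set $A\subseteq S_0$ with probability $\mu[A]/\sigma_j$, and then choose $S$ uniformly among the members of $\cH$ that contain $A$. A given $S$ is chosen with probability $\mu(S)\binom{|S\cap S_0|}j/\sigma_j$. Let $\nu_{S_0}$ be the distribution of $S\setminus S_0$.

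Put $\gamma=\frac56(1+\frac1{5p})$. Then $\gamma-1=\frac{1-p}{6p}\ge2a$, and so $\gamma^t\ge\binom tj(2a)^j$ for all integers $t\ge0$. It follows that for every $W$,
\begin{equation}\label{gain}
T_\mu(W\cup S_0)=\sum_S\mu(S)\gamma^{|S\cap S_0|}w_{S\setminus S_0}(W)\ge\sigma_j(2a)^j\,T_{\nu_{S_0}}(W).
\end{equation}

We now estimate $J(\nu_{S_0})$. Given $A$, the probability that $B\subseteq S\setminus S_0$ is zero if $B$ meets $A$, and is at most $\mu[A\cup B]/\mu[A]$ otherwise. By the Cauchy--Schwarz inequality,
\[
\nu_{S_0}[B]^2\le\sum_{\substack{A\subseteq S_0\setminus B\\ |A|=j}}\frac{\mu[A]}{\sigma_j}\cdot\frac{\mu[A\cup B]^2}{\mu[A]^2}.
\]
When we average over $S_0$, the condition $A\subseteq S_0$ contributes one more factor $\mu[A]$. Since $1/(30p)=a/2$, and since $\sigma_{i+j}a^i\le\sigma_j$ by the choice of $j$, we obtain
\begin{align}
\sum_{S_0}\mu(S_0)J(\nu_{S_0})
&\le\frac1{\sigma_j}\sum_{\substack{A\cap B=\emptyset\\|A|=j}}\mu[A\cup B]^2\left(\frac a2\right)^{|B|}
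=\sum_{i\ge0}\binom{i+j}j\frac{\sigma_{i+j}}{\sigma_j}\left(\frac a2\right)^i\nonumber\\
&\le\sum_{i\ge0}\binom{i+j}j2^{-i}=2^{j+1}.\label{loss}
\end{align}

By the Cauchy--Schwarz inequality and \eqref{plant},
\[
\big(\E\sqrt{Z_p}\big)^2\le\E T_\mu(W_p)\cdot\E\frac{Z_p}{T_\mu(W_p)}
=\sum_{S_0}\mu(S_0)\,\E\frac1{T_\mu(W_p\cup S_0)}.
\]
Using \eqref{gain}, Lemma~\ref{smooth}, \eqref{loss} and \eqref{maxterm}, in this order, we conclude that
\begin{equation}\label{32}
\big(\E\sqrt{Z_p}\big)^2\le\frac{8\cdot2^{j+1}}{\sigma_j(2a)^j}=\frac{16}{\sigma_ja^j}\le\frac{32}{M(64p)}.
\end{equation}

The usual tensor power trick removes the constant. Take $t$ disjoint copies of $(\Omega,\cH)$, and form the family of all unions of one member from each copy. This family is symmetric. Its normalized count is a product of $t$ independent copies of $Z_p$, and its second moment function is $M^t$. Applying \eqref{32} to it gives $(\E\sqrt{Z_p})^{2t}\le32/M(64p)^t$. Take $t$th roots and let $t\to\infty$.
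\end{proof}

Our last lemma evaluates $M$ for the copies of an $r$-uniform hypergraph $H$. It covers graphs and digraphs with $r=2$; in a digraph, degrees and connectivity ignore directions. In the present notation,
\begin{equation}\label{Psi}
\Psi(p)=\sum_{B\subseteq H}\mu[B]\,p^{-|B|}=\sum_{B\subseteq\Omega}\mu[B]^2p^{-|B|},
\end{equation}
where from now on $B$ and $B'$ denote non-empty connected edge sets. We use the standard fact that, if the maximum degree of $H$ is at most $\Delta$, then each vertex lies in at most $D^i$ connected subgraphs with $i$ edges, for some $D=D(r,\Delta)$.

\begin{lemma}\label{psi}
For every $H$ and $0<p\le 1$ we have $\ln M(p)\le\Psi(e^{-r}p)$. If $H$ has maximum degree at most $\Delta$ and $q(H)\le p\le1/2$, then also $\ln M(p)\ge\Psi(C'p)$ for some $C'=C'(r,\Delta)$.
\end{lemma}

\begin{proof}
Let $A\subseteq\Omega$ have $v$ vertices and components $A_1,\dots,A_t$. Write $(n)_v=n(n-1)\cdots(n-v+1)$. The number of embeddings of $A$ into $H$ is $(n)_v\,\mu[A]$, and it is at most the product of the corresponding numbers for the components. Since $(n/e)^v\le(n)_v\le n^v$ and $v\le r|A|$, we get
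\begin{equation}\label{comp}
\mu[A]\le e^{r|A|}\prod_i\mu[A_i].
\end{equation}
Hence, by \eqref{MS} and \eqref{Psi},
\[
M(p)\le\prod_{B\subseteq H}\left(1+\mu[B](e^r/p)^{|B|}\right)\le\exp\Psi(e^{-r}p).
\]

For the lower bound put $a=(1-p)/p$, $L=\max\{2D,e^r\}$ and $y=a/L$. Let $x_B=\mu[B]y^{|B|}$, and let $f_A$ be the product of $x_B$ over the components $B$ of $A$, with $f_\emptyset=1$. Since $q(H)y\le1/(2D)$, the sum of $x_B$ over the $B\subseteq H$ containing any given vertex is at most one.

The value $f_A$ depends only on the isomorphism type of $A$. Therefore $\Xi:=\sum_{A\subseteq H}f_A$ equals $\sum_{A\subseteq\Omega}\mu[A]f_A$. By the Cauchy--Schwarz inequality, \eqref{M} and \eqref{Psi},
\begin{equation}\label{dual}
\Xi^2\le M(p)\sum_{A\subseteq\Omega}f_A^2a^{-|A|}\le M(p)\exp\Psi(a/y^2)\le M(p)\exp\Psi(e^r/y).
\end{equation}

For $0\le z\le1$, let $\Xi(z)$ be obtained from $\Xi$ by replacing every $x_B$ by $zx_B$. Let $\Xi_B(z)$ be the same sum restricted to the sets $A$ that share no vertex with $B$. Then $\Xi'(z)=\sum_{B\subseteq H}x_B\,\Xi_B(z)$. Taking a product over the $B'\subseteq H$ that share a vertex with $B$, we also have
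\[
\Xi(z)\le\Xi_B(z)\prod_{B'}(1+x_{B'})\le e^{r|B|}\,\Xi_B(z).
\]
Thus $(\ln\Xi(z))'\ge\sum_{B\subseteq H}x_Be^{-r|B|}=\Psi(e^r/y)$. As $\Xi(0)=1$, integration gives $\ln\Xi\ge\Psi(e^r/y)$. Together with \eqref{dual}, this yields
\[
\ln M(p)\ge\Psi(e^r/y)\ge\Psi(2e^rLp).\qedhere
\]
\end{proof}

All statements of the introduction now follow.

\begin{proof}[Proof of Theorem~\ref{main}]
The first inequality is Lemma~\ref{negative} with $k=4$, and the second is Lemma~\ref{upper}. By Markov's inequality, the probability that $X>0$ and the lower bound in \eqref{law} fails is at most $1/\omega$. The upper bound fails with probability at most $1/\sqrt\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hitting}]
Let $1\le m\le N$ and $p=m/N$. The most likely number of edges of $G(n,p)$ is $m$, so this number occurs with probability at least $1/(N+1)$. Conditioned on it, $G(n,p)$ is distributed as $G_m$. By Theorem~\ref{main} with $\omega=N^5$, the probability that $X(G_m)$ is positive and violates the stated bounds is at most $2(N+1)N^{-5/2}$. The sum over $m$ is $O(N^{-1/2})$.
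\end{proof}

\begin{proof}[Proof of Corollary~\ref{first}]
Write $q=q(H)$ and let $k=\lfloor(\eps p/(2q))^{1/3}\rfloor$, which tends to infinity. For $k\ge4$, Lemma~\ref{negative} and \eqref{Mq} give
\[
\Pr\left(0<Z_p\le e^{-\eps\ell}\right)\le\exp\left(-\Big(\frac k2-1\Big)\eps\ell+\frac{k^4\ell q}{4p}\right)\le e^{-k\eps\ell/8}.
\]
Also $\Pr(Z_p\ge e^{\eps\ell})\le e^{-\eps\ell}$. This proves the first two claims.

Conditioned on $X>0$, a uniformly random copy of $H$ inside $W_p$ has distribution $\mu$, by symmetry. Hence $\mu[A]\,\Pr(X>0)\le\Pr(A\subseteq W_p)=p^{|A|}$ for all $A$ and $p$. Taking $p=p_c$ gives $q\le2p_c$. Finally, $W_p$ contains the union of $\lfloor p/p_c\rfloor$ independent copies of $W_{p_c}$ under a suitable coupling, so $X>0$ a.a.s.\ when $p\gg p_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
Apply Lemma~\ref{psi} at the densities $64p$ and $p/64$, and then use Theorem~\ref{main}.
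\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
In each case $\lambda\to\infty$ forces $p\to0$. Since $X>0$ a.a.s., we also have $q(H)\le2p$. By Theorem~\ref{bounded}, it suffices to show that $\Psi(cp)=\Theta(\lambda)$ for $c\in\{C,1/C\}$. A constant factor in $p$ does not change the order of $\lambda$, so we suppress $c$.

Below, $C_1,C_2$ depend only on $r$ and $\Delta$. The number of connected $B\subseteq H$ with $v$ vertices is at most $nC_1^v$. Embedding such a $B$ one vertex at a time shows that
\begin{equation}\label{muB}
\mu[B]\le n(r\Delta)^{v-1}/(n)_v\le C_1^vn^{1-v}.
\end{equation}
If each of these $B$ has at most $e_v$ edges, their total contribution to $\Psi(p)$ is thus at most $C_2^vn^{2-v}p^{-e_v}$. Single edges contribute exactly $\ell^2/(Np)$, which gives the lower bounds in (a) and (c).

In case (a), put $d=n^{r-1}p$, so that $\lambda=\Theta(n/d)$. There are a.a.s.\ no isolated vertices, so $d\to\infty$. Every connected $B$, other than a whole cycle, has $(v-1)/(r-1)$ edges. Hence
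\[
\Psi(p)\le n\sum_{v\ge r}C_2^v\,d^{-(v-1)/(r-1)}+n^2C_2^n\,d^{-n/(r-1)}=O(n/d).
\]

In case (b), there are boundedly many connected types $F'$, each with $c(F',H)=\Theta(n)$. The claim follows from the definition of $\Psi$.

In case (c), any $v\le n/3$ vertices miss two consecutive vertices of the cycle. They therefore span a subgraph of the square of a path, and we may take $e_v=2v-3$. For larger $v$ we take $e_v=2v$. If $K$ is large, this gives
\[
\Psi(p)\le n^2p^3\sum_{v\ge2}\left(\frac{C_2}{np^2}\right)^v+n^2\sum_{v>n/3}\left(\frac{C_2}{np^2}\right)^v=O(1/p).
\]

It remains to treat the hitting times. In case (a), \eqref{comp} and \eqref{muB} give $q(H)=O(n^{1-r})$. Moreover $\tau=\Theta(n\ln n)$ a.a.s.: the lower bound comes from isolated vertices, and the upper bound from the theorem of~\cite{FKNP} stated in the proof of Theorem~\ref{spread} below.

For $K_s$-factors the same inequalities give $q(H)=O(n^{-2/s})$. By~\cite{JKV}, the density $p=\tau/N$ a.a.s.\ satisfies $n^{s-1}p^{\binom s2}=\Theta(\ln n)$, and at this density the maximum in (b) is attained by $F'=K_s$.

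In both cases, then, a.a.s.\ $q(H)\ll\tau/N\ll1$ and $\lambda=\Theta(n/\ln n)$ at $p=\tau/N$. Theorems~\ref{hitting} and~\ref{bounded} complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{conc}]
The first implication is Chebyshev's inequality. If $Z_p\to1$ in probability, then $\liminf\E\sqrt{Z_p}\ge1$, and Lemma~\ref{upper} gives $M(64p)\to1$. If $M(64p)\to\infty$, the same lemma gives $\E\sqrt{Z_p}\to0$. The last implication follows from the Paley--Zygmund inequality $\Pr(Z_p\ge1/2)\ge1/(4M(p))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spread}]
We use the following theorem of~\cite{FKNP}. There is an absolute constant $K_0$ such that, for every $q$-spread family of $\ell$-sets and $K_0q\ln\ell\le p\le1$, the set $W_p$ contains a member of the family with probability tending to one as $\ell\to\infty$. (It is stated there, equivalently, for random subsets of a given size.)

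The subfamily $\cG$ of Lemma~\ref{prune} is $4q$-spread, because $\mu(\cG)\ge1/4$. With $K=4K_0$ we therefore have $Z_p^{\cG}>0$ with probability tending to one. By Lemma~\ref{prune} and Markov's inequality,
\[
\Pr\left(0<Z_p^{\cG}<\frac1{\omega M(p/512)}\right)\le\frac{2^{14}}\omega .
\]
Since $Z_p\ge Z_p^{\cG}$, the lower bound follows from \eqref{Mq}. The final claim follows from $q/p\le1/(K\ln\ell)$ and Markov's inequality for $X$.
\end{proof}

\section{Concluding remarks}

We have shown that the typical non-zero value of any subgraph count is its mean divided by its normalized second moment, the latter taken at a comparable density. Some change of density is needed in the upper bound. For Hamilton cycles with $n^{-1/2}\ll p\ll1$ one has $\ln M(p)\sim2/p$, whereas $\ln(\E X/X)\sim1/p$ by~\cite{Janson}. Our proofs give neither the best constant nor a limiting distribution. It would be interesting to know whether $\ln X$ is asymptotically normal for every sequence of graphs of bounded degree when $p_c\ll p\ll1$.

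The failure probability in Corollary~\ref{first} allows a union bound over exponentially many graphs. There are at most $4^n$ isomorphism types of trees on $n$ vertices, and those of maximum degree at most $\Delta$ have $q=O_\Delta(1/n)$. By Montgomery's theorem~\cite{Montgomery}, $G(n,p)$ a.a.s.\ contains all of the latter when $p\ge C_\Delta\ln n/n$. It follows that in this range a.a.s.\ every one of them appears at least $(1-o(1))^n$ times as often as expected.

Finally, Lemma~\ref{negative} is false without symmetry. Let $p=1/2$. Let $\cH$ consist of the transversals of $\ell$ disjoint blocks of size $200$, together with $2^\ell$ pairwise disjoint $\ell$-sets outside these blocks. Then $\E X>100^\ell$ and $M(p/64)=O(2^\ell)$. As $\ell\to\infty$, however, $W_p$ is very likely to miss some block entirely, and $\Pr(X=1)\to1/e$.

\end{document}
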